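\documentclass[12pt]{amsart}

\usepackage[english]{babel}
\usepackage{amssymb, amsmath, amsthm, enumerate}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{ex}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\title[Trailing zeros of factorials in three bases]{On the trailing zeros of $(2n)!$ and $(n!)^2$ in bases $3$, $5$ and $7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Graham asked whether $(2n)!$ and $(n!)^2$ infinitely often have the same number of trailing zeros in each of the bases $3$, $5$ and $7$, that is, whether $\binom{2n}{n}$ is infinitely often coprime to $105$. We prove that for infinitely many $n$ these numbers agree in one prescribed base and differ by at most $(\log n)^{o(1)}$ in the other two. This follows from a general theorem on integers with restricted digits in three bases, whose proof rests on an entropy contraction inequality.
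\end{abstract}
\maketitle

\section{Introduction} \label{sec:Introduction}

The position of the last nonzero digit of $n!$ in a prime base $p$ is given by Legendre's formula
$$\nu_p(n!)=\frac{n-s_p(n)}{p-1},$$
where $\nu_p$ is the $p$-adic valuation and $s_p$ the sum of base-$p$ digits. Questions about the last nonzero digits of $n!$ in a composite base are therefore questions about the digits of $n$ in several prime bases at once.

For typical $n$ these are well understood. Deshouillers and Ruzsa \cite{DR11} found the frequencies of the last nonzero digit of $n!$ in base $12$, and Sobolewski \cite{So18} did so for every base and every string of digits. Strings of frequency zero come from integers with atypical digits, which are much harder to control. Spiegelhofer \cite{Sp23} showed that $s_2(n)=s_3(n)$ infinitely often. This led to the proof by Deshouillers, Jelinek and Spiegelhofer \cite{DJS24} that in base $12$ every nonzero digit occurs infinitely often. See \cite{DS25, Je26} for further results on two bases, and \cite{MS26} for any number of bases when the digit sums are close to their means.

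The best known problem of this kind with three bases is due to Graham (see \cite{Po15}). It asks whether
$$\nu_p((2n)!)=2\nu_p(n!)\qquad\text{for } p=3,5,7$$
holds for infinitely many $n$. By Kummer's theorem, this means that all base-$p$ digits of $n$ are smaller than $p/2$ for each of the three primes. Erd\H{o}s, Graham, Ruzsa and Straus \cite{EGRS75} solved the corresponding problem for any two odd primes. The case of $3,5,7$ is close to critical: a heuristic of Pomerance \cite{Po15} predicts only about $N^{0.026}$ solutions up to $N$.

Approximate results have been obtained for large primes. Improving on Croot, Mousavi and Schmidt \cite{CMS24}, Bloom and Croot \cite{BC25} proved that for any three primes exceeding $10^{94}$ and any $\eps>0$, the valuations of $\binom{2n}{n}$ at these primes are infinitely often all at most $\eps\log n$. They expect their method to give $(\log n)^{1-c}$. They describe $(\log n)^{1/2+o(1)}$ as its apparent limit, even under a quantitative form of Schanuel's conjecture.

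We obtain the bound $(\log n)^{o(1)}$, unconditionally and for the primes $3,5,7$ themselves. We do not prove Graham's conjecture. Section \ref{sec:Main} states the results and identifies the obstacle that remains.

\section{Main results}\label{sec:Main}

\begin{thm}\label{thm:graham}
Let $\eps>0$ and $p\in\{3,5,7\}$. For all sufficiently large $N$ there are at least $N^{1/100}$ integers $n\le N$ such that $p\nmid\binom{2n}{n}$ and
$$\nu_3\binom{2n}{n}+\nu_5\binom{2n}{n}+\nu_7\binom{2n}{n}\le(\log n)^{\eps}.$$
\end{thm}

We deduce this from a result on general digit sets. Logarithms are taken to base $2$, and $H$ denotes Shannon entropy. Let $\mu$ be a probability measure on the digits $\{0,\ldots,q-1\}$, identified with $\Z/q\Z$. Let $\eta(\mu)$ be the least $\eta$ such that
$$\log q-H(P*\mu)\le\eta\,(\log q-H(P))$$
for all probability measures $P$ on $\Z/q\Z$. This is the strong data processing constant of Ahlswede and G\'acs \cite{AG76} for the operation of adding a random digit. Taking $P$ to be a point mass gives $\eta(\mu)\ge1-H(\mu)/\log q$.

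\begin{thm}\label{thm:general}
Let $q_1,q_2,q_3\ge3$ be pairwise coprime odd integers. Let $\mu_j$ be a probability measure on the base-$q_j$ digits whose support $D_j$ contains two consecutive integers. Assume that
$$\eta(\mu_1)+\eta(\mu_2)+\eta(\mu_3)<1,$$
and put $\theta=\sum_jH(\mu_j)/\log q_j-2>0$. For every $\eps>0$ and all large $N$ there are a set $E$ of at most $(\log N)^\eps$ positions and at least $N^{\theta-\eps}$ integers $0\le n\le N$ with the following properties. All base-$q_1$ digits of $n$ lie in $D_1$. For $j=2,3$, all base-$q_j$ digits of $n$ in positions outside $E$ lie in $D_j$.
\end{thm}

Leading zeros are not counted as digits here.

\begin{ex}\label{ex:357}
Let $\sigma_3$ be uniform on the base-$3$ digits $0,1$, and let $\sigma_5$ be uniform on the base-$5$ digits $0,1,2$. Let $\sigma_7$ give the base-$7$ digits $0,1,2,3$ the masses $\frac8{26},\frac5{26},\frac5{26},\frac8{26}$. In Lemma \ref{lem:constants} we show that
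$$\eta(\sigma_3)+\eta(\sigma_5)+\eta(\sigma_7)\le0.37+\frac9{28}+\frac4{13}=0.9991\ldots.$$
So Theorem \ref{thm:general} applies, with $\theta=0.0121\ldots$.
\end{ex}

The set $E$ is explicit. Apart from $(\log\log N)^{O(1)}$ positions, it consists of short neighborhoods of certain resonant scales. At such a scale, three fractions with few nonzero signed digits in the respective bases have an abnormally small sum. We can show that resonant scales are very rare, but we cannot exclude them.

\section{Preliminaries}\label{sec:Prelim}

We write $\|t\|$ for the distance from $t$ to $\Z$. Implied constants may depend on the bases and the digit measures. All random variables take finitely many values. We write $I$ for mutual information and $D(\cdot\|\cdot)$ for relative entropy. We write $X\prec Y$ if the value of $Y$ leaves $O(1)$ possibilities for $X$, so that $H(X\mid Y)=O(1)$. If $X\prec Y\prec X$, we write $X\approx Y$. We recall Gibbs' inequality
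\begin{equation}\label{eq:gibbs}
H(X)+\E\log f(X)\le\log\sum_xf(x),
\end{equation}
with equality when the law of $X$ is proportional to $f$.

A \emph{place} is a pair $(j,k)$ with $j\in\{1,2,3\}$ and $k\ge0$. Its \emph{level} is $k\log q_j$, and the digit of $x\in\Z$ at this place is
$$d_{j,k}(x)=\lfloor x/q_j^k\rfloor\bmod q_j.$$
For integers $a\le b$, the symbol $[a,b)$ also denotes the set of places with level in this interval. For a set $S$ of places, $x_S$ is the vector of digits of $x$ at $S$, and $S_j$ is the part of $S$ in base $q_j$. The \emph{size} of $S$ is $|S|=\sum_{(j,k)\in S}\log q_j$. A \emph{run} is a set of consecutive places in one base. We add digit strings on a run of length $l$ as residues modulo $q_j^l$. Finally, put
$$k_j(u)=\lceil u/\log q_j\rceil,\qquad x^{(u)}=\lfloor x/2^u\rfloor.$$

We use three known results.

\smallskip
\noindent\textbf{(A)} \emph{Let $\alpha_1,\ldots,\alpha_k$ be real, let $H_1,\ldots,H_k$ be positive integers and let $T\ge1$. Suppose that $\|\sum m_i\alpha_i\|\ge1/T$ for all nonzero integer vectors with $|m_i|<H_i$. Then for any $\beta_i$, every interval of length $T$ contains $O_k(T/\prod H_i)$ integers $t$ with $\|t\alpha_i-\beta_i\|\le1/H_i$ for all $i$.}

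To see this, majorize each condition by a sum of $O(1)$ Fej\'er kernels, and the interval by a nonnegative function with Fourier transform supported in $(-1/T,1/T)$. Only the zero frequency survives.

\smallskip
\noindent\textbf{(B)} (Baker's theorem \cite{BW93}.) \emph{Let $i\ne j$, $h\ge1$ and $L\ge2$. If $z,z'\le2^h$ are positive integers and $k,k'$ are integers with $|k|,|k'|\le L$, then $|\ln(z/z')+k\ln q_i-k'\ln q_j|$ is either zero or at least $2^{-O(h\log L)}$.}

\smallskip
\noindent\textbf{(C)} (Habegger \cite[Theorem 6 of the arXiv version]{Ha18}.) \emph{Let $X\subset\R^d$ be closed and definable in $\R_{\mathrm{an}}$, and let $\eps>0$. There are $C\ge1$ and $\vartheta\in(0,1]$ with the following property. For $\lambda\ge1/\vartheta$ and $T\ge1$ there are at most $CT^\eps$ cells contained in $X$ such that every point of $X$ within $C^{-1}T^{-\lambda}$ of a rational point of height at most $T$ is within $T^{-\vartheta\lambda}$ of one of these cells.}

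Here a \emph{cell} is a connected open subset of the nonsingular locus of a real algebraic set of the same dimension.

\section{Proofs}\label{sec:proofs}

As in \cite{EGRS75, CMS24, BC25}, we choose the digits of $n$ from the top down. We use blocks of $s\asymp\log\log N$ levels. Whether a block can be filled in depends on the position of the higher digits relative to the three bases. Proposition \ref{prop:variance} shows that, away from the resonant scales, the unfavorable positions form a set of density $2^{-\kappa s}$.

The main difficulty is that the positions we can actually reach might all lie in this small set. Proposition \ref{prop:contraction} excludes this. We show that a loss of entropy in some digits forces a proportionally larger loss in a larger set of digits, which cannot go on indefinitely. This step uses the hypothesis on $\eta$ and the local equidistribution provided by Proposition \ref{prop:slices}. Lemmas \ref{lem:range} and \ref{lem:resonant} count the levels where the argument fails.

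We begin with a reduction. Let $\mu^{(l)}$ be the law of a base-$q^l$ digit made of $l$ independent base-$q$ digits with law $\mu$.

\begin{lem}\label{lem:stable}
We have $\eta(\mu^{(l)})\le\eta(\mu)$. Moreover, for each $\eps>0$ there is $\delta>0$, independent of $q$, such that $\|\mu'-\mu\|_1\le\delta$ implies $\eta(\mu')\le\eta(\mu)+\eps$.
\end{lem}
\begin{proof}
Let $Z=V+A$ modulo $q^l$, where $A$ has law $\mu^{(l)}$ and is independent of $V$. The digits $V_{<k},A_{<k}$ determine $Z_{<k}$ and the carry into position $k$. Hence
$$\log q-H(Z_k\mid Z_{<k})\le\log q-H(V_k+A_k\mid V_{<k})\le\eta(\mu)(\log q-H(V_k\mid V_{<k})).$$
Summing over $k$ gives the first claim.

Put $\phi(t)=t\ln t-t+1$ and $\psi(t)=\phi(1+|t|)$. Then $\psi$ is convex, $\psi(Kt)\le K^2\psi(t)$ for $K\ge1$, and $\psi(t-1)\le\phi(t)\ll\psi(t-1)$. For $t,t'\ge0$ we have
$$\phi(t')\le(1+\eps)\phi(t)+C_\eps\psi(t'-t).$$
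Indeed, the first term suffices if $|t'-t|$ is at most a small multiple of $|t-1|$, and the second suffices otherwise.

Let $f$ be the density of $P$ with respect to the uniform measure. Apply the inequality to the values of $f*\mu$ and $f*\mu'$, whose difference is $(f-1)*(\mu'-\mu)$. For $\delta\le1$, convexity bounds the mean of $\psi$ of this difference by $\delta\,\E\psi(f-1)\le\delta\,\E\phi(f)$. Since $\E\phi(f)=(\log q-H(P))\ln2$, we get $\eta(\mu')\le(1+\eps)\eta(\mu)+C_\eps\delta$.
\end{proof}

Replace $q_j$ by $q_j^l$, and replace $\mu_j$ by $\mu_j^{(l)}$ conditioned on the digits of mass at most $2^{-l(H(\mu_j)-\eps')}$. For large $l$ the hypotheses of Theorem \ref{thm:general} persist, by the law of large numbers and Lemma \ref{lem:stable}. As $\eps'>0$ is arbitrary, we may assume that
\begin{equation}\label{eq:c}
c:=1-\sum_j\frac{\log(q_j\max\mu_j)}{\log q_j}>0,
\end{equation}
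and it suffices to produce $N^{c-\eps}$ integers.

Define
$$w_{a,b}(x)=\prod_{(j,k)\in[a,b)}q_j\mu_j(d_{j,k}(x)),\qquad
\Sigma(M)=\sup_{a\ge0,\ y\in\Z}2^{-M}\sum_{0\le t<2^M}w_{a,a+M}(y+2^at).$$
The function $w_{a,b}$ is periodic with mean $1$, and $w_{a,b}\ll2^{(1-c)(b-a)}$. Its base-$q_j$ factor $w^j_{a,b}$ is constant on intervals of length at least $2^a$. So for any integers $y_1,y_2,y_3$ the Chinese Remainder Theorem gives
\begin{equation}\label{eq:thick}
\sum_{0\le t<2^M}\prod_j\max_{|h|\le K2^a}w^j_{a,a+M}(y_j+2^at+h)\ll_K2^M\Sigma(M).
\end{equation}
In particular $1\le\Sigma(M+M')\ll\Sigma(M)\Sigma(M')$.

For a random integer $x$ with $w_{a,b}(x)>0$, put
$$\Phi(a,b)=H(x^{(a)}\mid x^{(b)})+\E\log w_{a,b}(x)-(b-a).$$
This is additive over adjacent intervals. By \eqref{eq:gibbs} and \eqref{eq:thick} we have $\Phi(a,b)\le\log\Sigma(b-a)+O(1)$.

Part (i) of the next result is a form of the slicing theorem of Corso and Shmerkin \cite{CS24}, which extends \cite{Sh19, Wu19}. We include a proof because we also need (ii). The use of the central limit theorem at each scale comes from Hochman \cite{Ho14}. The alternating chain is modeled on the entropic Balog--Szemer\'edi--Gowers argument \cite{Ta10}.

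\begin{prop}\label{prop:slices}
Let the $\mu_j$ be any digit measures satisfying \eqref{eq:c}.
\begin{enumerate}[\upshape(i)]
\item We have $\Sigma(M)=2^{o(M)}$.
\item If $b-a\to\infty$ and $\Phi(a,b)\ge-o(b-a)$, then
$$\sum_{(j,k)\in[a,b)}\E\,\big\|\operatorname{law}(d_{j,k}(x)\mid x^{(b)})-\mu_j\big\|_1=o(b-a).$$
\end{enumerate}
\end{prop}
\begin{proof}
The limit $\gamma=\lim M^{-1}\log\Sigma(M)\ge0$ exists. Consider any sequence of random integers $x$ and ranges $[a_0,b_0)$ with
$$b_0-a_0\to\infty,\qquad\Phi(a_0,b_0)\ge(\gamma-o(1))(b_0-a_0).$$
Such sequences exist by the equality case of \eqref{eq:gibbs}. We show that $\gamma=0$ and that the average of $D(d_{j,k}(x)\|\mu_j)$ over the range tends to $0$. This gives (i). It also gives (ii): by (i) and Markov's inequality most conditional laws of $x$ given $x^{(b)}$ have $\Phi(a,b)\ge-o(b-a)$, and Pinsker's inequality applies.

Let $\langle\cdot\rangle$ denote the average over $b\in[a_0,b_0]$, followed by the limit along an arbitrary nonprincipal ultrafilter. The parameters introduced below are fixed before this limit is taken.

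\emph{Step 1.} Put
$$a=b-M,\qquad y_b=2^bx^{(b)},\qquad C=C_{b,M}=(y_b)_{[a,b)},\qquad t=x^{(a)}-2^Mx^{(b)}.$$
The value of $C$ determines $x-2^at$ modulo each $q_j^{k_j(b)}$, up to $O(2^a)$. Applying \eqref{eq:gibbs} and \eqref{eq:thick} conditionally on $C$, we get
$$\Phi(a,b)+I(t;x^{(b)}\mid C)\le\log\Sigma(M)+O(1).$$
Since $\langle\Phi(a,b)\rangle\ge\gamma M$, it follows that $\langle I(t;x^{(b)}\mid C)\rangle=o(M)$.

Let $h(M)=\langle H(C_{b,M})\rangle$. For $r\ge1$ put
$$F=(y_b)_{[a-r,a)},\qquad\varphi(t)=(2^at)_{[a-r,a)},\qquad F'=F+\varphi(t).$$
Then $F'\approx C_{a,r}$ and $(C,F)=C_{b,M+r}$, so
\begin{equation}\label{eq:subadd}
h(r)+O(1)\ge\langle H(F'\mid C)\rangle\ge\langle H(F\mid C,t)\rangle\ge h(M+r)-h(M)-o(M).
\end{equation}
Hence $h(M)/M$ tends to a limit $d\le3$. Take $M=13r$ and let $r\to\infty$. Every term of \eqref{eq:subadd} is then $dr+o(r)$, and therefore
\begin{equation}\label{eq:indep}
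\langle I(t;F\mid C)\rangle+\langle I(t;F'\mid C)\rangle=o(r).
\end{equation}
In Steps 2 and 3 we prove that $d=3$.

\emph{Step 2.} Fix $\eps>0$. The bound $\Phi(u-m_0,u)\le\gamma m_0+o(m_0)$ holds conditionally on each value of $x^{(u)}$, and the average is at least $\gamma m_0$. So for large $m_0$ the conditional value is at least $-cm_0/2$, outside an event of average probability at most $\eps$. Since $w_{u-m_0,u}\ll2^{(1-c)m_0}$, the conditional entropy of $x^{(u-m_0)}$ is then at least $2$. Thus, outside this event, the conditional variance of $2^{-l}x^{(u-l)}$ is at least some $\sigma^2=\sigma^2(\eps)>0$ for all $l\ge m_0$.

Let $k=4^m$ with $m\ge m_0$. Conditionally on $C$, construct a Markov chain as follows. Start with $F_0$ distributed as $F$. For odd $i$, draw $t_i$ from the law of $t$ given $F=F_{i-1}$, and put $F_i=F_{i-1}+\varphi(t_i)$. For even $i$, draw $t_i$ from the law of $t$ given $F'=F_{i-1}$, and put $F_i=F_{i-1}-\varphi(t_i)$. Each $t_i$ is distributed as $t$, and $F_k$ as $F$. By \eqref{eq:indep},
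$$\langle kH(t\mid C)-H(t_1,\ldots,t_k\mid C,F_0)\rangle=o(r).$$

Let $\mathcal H_u=(C,F_0,t_1^{(u)},\ldots,t_k^{(u)})$. Expand the last estimate by the chain rule in groups of $2m$ binary digits, from the top. All terms are nonnegative. By Pinsker's inequality, on average over $2m\le u\le M$, the law of $(t_i^{(u-2m)})_i$ given $\mathcal H_u$ is within $o(1)$ of the product of the laws of $t_i^{(u-2m)}$ given $(C,t_i^{(u)})$. The alphabet has size bounded in terms of $m$, so we may compute entropies under this product law.

Put $T=t_1-t_2+\cdots-t_k$. Up to $O(1)$, the number $T/2^u$ equals $\sum\pm t_i^{(u-2m)}/k$. Under the product law the summands are independent, each in an interval of length $1$. Their total variance is at most $k$. Conditioning on less information does not decrease the mean conditional variance. So the total variance is at least $\sigma^2k/2$, outside an event of average probability $2\eps$.

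The upper bound on the variance gives $H(T^{(u+m)}\mid\mathcal H_u)=O(1)$. Where the lower bound holds, the Berry--Esseen theorem shows that $T^{(u)}$ has conditional entropy at least $m-O_\eps(1)$. Hence, on average over $u$,
$$H(T^{(u)}\mid T^{(u+m)},C,F_0)\ge(1-2\eps)m-O_\eps(1).$$
Sum over $u$ and divide by $m$. For $m$ large and then $r$ large we obtain
\begin{equation}\label{eq:Tfull}
\langle H(T\mid C,F_0)\rangle\ge(1-3\eps)M.
\end{equation}

\emph{Step 3.} Put $\alpha_j=2^a/q_j^{k_j(a)}$. Call $a$ good if $\|\sum m_j\alpha_j\|\ge2^{-13r}$ for all nonzero integer vectors with $|m_j|\le q_j2^r$. We claim that the other levels have density $O(2^{-r/3})$.

We have $\alpha_j=q_j^{-\{z_j\}}$ with $z=(-a/\log q_j)_j$. These points $z$ are equidistributed in a closed subgroup $\Gamma$ of $(\R/\Z)^3$, uniformly over long ranges of $a$. The tangent space of $\Gamma$ is rational, and $2,q_1,q_2,q_3$ are pairwise multiplicatively independent. So no coordinate vanishes identically on this space, and it lies in no plane $\zeta_i\ln q_i=\zeta_j\ln q_j$. Choose a tangent vector $\zeta$ with the numbers $\zeta_j\ln q_j$ distinct and nonzero.

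Along a unit segment in the direction $\zeta$, the function $f=\sum m_j\alpha_j$ consists of $O(1)$ smooth pieces. By the Vandermonde determinant,
$$\max_{1\le i\le3}|f^{(i)}|\gg\max_j|m_j|\gg|f^{(4)}|.$$
Hence $f$ is within $2^{-13r}$ of a given integer on a set of measure $O(2^{-13r/3})$. There are $O(2^{4r})$ choices of the $m_j$ and this integer, which proves the claim.

Let $a$ be good. By (A), each value of $\varphi(T)$ comes from $O_k(2^{M-3r})$ values of $T$. Moreover, $F_k-F_0$ equals $\varphi(T)$ up to $O(k)$ carries. Thus
$$H(F\mid C)\ge H(F_k\mid C,F_0)\ge H(T\mid C,F_0)-M+3r-O_k(1).$$
With \eqref{eq:Tfull} this gives $d\ge3-39\eps$, so $d=3$.

\emph{Step 4.} Since $(C,t)\prec(x_{[a,b)},t)$, we have
$$H(x_{[a,b)})\ge H(C)+H(x^{(a)}\mid x^{(b)})-M-O(1).$$
Therefore
\begin{align*}
\sum_{(j,k)\in[a,b)}D(d_{j,k}(x)\|\mu_j)&\le3M-H(x_{[a,b)})-\E\log w_{a,b}(x)+O(1)\\
&\le3M-H(C)-\Phi(a,b)+O(1).
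\end{align*}
The average of the right side is at most $o(M)-\gamma M$. The left side is nonnegative, so both assertions follow.
\end{proof}

For $3\le a\le b$, let $\tau(a,b)$ be the least integer $\tau\ge b$ such that
$$|\xi_1+\xi_2+\xi_3|\ge2^{-\tau}$$
for all nonzero triples with $\xi_j\in q_j^{-k_j(b)}\Z$ and $|\xi_j|\le2^{-a}$. The sum never vanishes, as the bases are coprime, so $\tau(a,b)\le3b+O(1)$.

If the binary digits of $x$ are revealed from the top, only some of them carry new information about $x_S$. The next lemma locates them.

\begin{lem}\label{lem:active}
Let $S\subset[a,b)$ be a union of $k$ runs, and let $\tau=\tau(a,b)$. There are functions $Y_u\prec x_S$ of $x^{(u)}$, for $a\le u\le\tau$, and $O(1)$ disjoint intervals $[u,u')\subset[a,\tau)$, called \emph{active}, with the following properties. All constants may depend on $k$.
\begin{enumerate}[\upshape(i)]
\item The active intervals have total length $|S|+O(1)$. They contain all of $S$ except a set of size $O(1)$.
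\item For every random integer $x$,
$$H(x_S)\ge\sum_{[u,u')\text{ active}}H(Y_u\mid Y_{u'})-O(1).$$
\item For each active $[u,u')$ there is an integer $z$, depending only on $x^{(u')}$, such that $\big((x-z)^{(u)},x_{S\cap[u,u')}\big)\prec(Y_u,Y_{u'})$.
\end{enumerate}
\end{lem}
\begin{proof}
If the $i$-th run occupies positions $l,\ldots,l'-1$ in base $q$, put $\alpha_i=q^{-l'}$ and $H_i=q^{l'-l}$. Define
\begin{align*}
B(\lambda)&=\{h\in\Z:\|h\alpha_i\|\le\lambda/H_i\text{ for all }i\},\\
B(\lambda,u)&=B(\lambda)+\{h\in\Z:|h|\le\lambda2^u\}.
\end{align*}
Let $\mathcal N_u\subset\Z$ be a maximal set in which no two distinct elements differ by an element of $B(1,u)$. By subdividing each coordinate, we see that a translate of $B(\lambda,u)$ contains $O_\lambda(1)$ points of $\mathcal N_u$. Choose $Y_u\in\mathcal N_u$ with $2^ux^{(u)}-Y_u\in B(1,u)$. Then
$$Y_a\approx x_S,\qquad Y_{u'}\prec Y_u\ \ (u\le u'),\qquad x_{S\cap[u,\tau)}\prec Y_u,\qquad\#\mathcal N_a\asymp2^{|S|}.$$
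By (A), the vector $x_S$ takes $\gg2^{|S|}$ values on each interval $y+[0,2^\tau]$. For distinct $y\in\mathcal N_\tau$ these sets of values are disjoint. Hence $\#\mathcal N_\tau=O(1)$.

We claim that $[a,\tau)$ splits into $O(1)$ intervals $[u,u')$, each of one of two kinds:
\begin{align*}
\text{passive:}&\quad\{h\in\Z:|h|\le2^{u'}\}\subset B(O(1),u),\\
\text{active:}&\quad B(1)\cap[-2^{u'},2^{u'}]\subset[-2^u,2^u].
\end{align*}
Consider the lattice of points $(h,H_1(h\alpha_1-m_1),\ldots,H_k(h\alpha_k-m_k))$ with $h,m_i\in\Z$. Let $V_u$ be the span of its points in the box $R_u=[-2^u,2^u]\times[-1,1]^k$. This space changes at most $k+1$ times.

Suppose that $V_u=V$ for $u_0\le u\le u_1$. Let $A$ be the supremum of the first coordinate on $V\cap(\R\times[-1,1]^k)$. Every point of $V$ differs from a lattice point by an element of $(k+1)R_{u_0}$. So all integers $|h|\le A$ lie in $B(k+2,u_0)$, and the part of the range below $\log A$ is passive. Every $h\in B(1)$ with $|h|\le2^{u_1}$ satisfies $|h|\le A$, so the part above $\log A$ is active. The remaining intervals have length $1$ and are passive. This proves the claim.

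On a passive interval we have $Y_u\approx Y_{u'}$ and $\#\mathcal N_u\asymp\#\mathcal N_{u'}$. Also $x_{S\cap[u,u')}\prec x^{(u')}$, which forces $|S\cap[u,u')|=O(1)$.

On an active interval, the part of $B(\lambda,u)$ in any interval of length $\lambda2^{u'}$ is covered by $O_\lambda(1)$ intervals of length $2^u$. Hence $Y_u$ takes each value $O(1)$ times on the points $y+2^ut$ with $y\in\mathcal N_{u'}$ and $0\le t<2^{u'-u}$. Conversely, $O(2^{u'-u})$ translates of $B(1,u)$ cover $B(1,u')$. Thus $\#\mathcal N_u\asymp2^{u'-u}\#\mathcal N_{u'}$. This proves (i), and (ii) follows from the chain rule.

For (iii), write $2^{u'}x^{(u')}=Y_{u'}+h+h'$ with $h\in B(1)$ and $|h'|\le2^{u'}$, and put $z=Y_{u'}+h$. Then $|x-z|\le2^{u'+1}$ and $x-z\in Y_u-Y_{u'}+B(3,u)$, so the covering property applies.
\end{proof}

From now on $s$ is a large integer. A \emph{block} is a set $[v,v+s)$ with $s\mid v$. A \emph{scheme} assigns a measure $\pi_{j,k}$ to each place. For each $j$ and each block, this measure is either $\mu_j$ throughout or uniform throughout. We define $W_{a,b}$ and $\Phi(a,b)$ for a scheme in the same way as $w_{a,b}$ and $\Phi(a,b)$, with $\pi_{j,k}$ in place of $\mu_j$. Proposition \ref{prop:slices} applies within each block.

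Given $m\ge1$ and a multiple $v\ge8s$ of $s$, put
$$S(v)=[v-4s,v+3s),\qquad b_0=v+3s,\qquad b_{i+1}=\tau(v-4s,b_i),\qquad r(v)=b_m.$$
The following proposition is the central step of the paper.

\begin{prop}\label{prop:contraction}
For each $\kappa>0$ there are $m\ge1$ and $\delta>0$ such that the following holds for large $s$. Consider a scheme that is uniform on $S(v)$. Let $x$ be a random integer with $\Phi(u,u+s)\ge-\delta s$ for every multiple $u$ of $s$ with $v-4s\le u<r(v)$. Then
$$H(x_{S(v)})>|S(v)|-\kappa s.$$
\end{prop}
\begin{proof}
Fix $m$, and let $s\to\infty$ and $\delta\to0$. Put $\eta_j=\eta(\mu_j)$, $\eta=\sum\eta_j$ and $\rho_j=\eta_j/(1-\eta_j)$. In this proof we number the bases so that $\rho_1\ge\rho_2\ge\rho_3\ge\rho_4:=0$. Define
$$\Delta(S)=\sum_{(j,k)\in S}H(\pi_{j,k})-H(x_S),\qquad\bar h_{j,k}=\log q_j-H(\pi_{j,k}).$$
Let $S\subset[v-4s,b_i)$, with $i<m$, be a union of $O(1)$ runs of total size $O(s)$. Let $\mathcal A$ be the set of places in its active intervals, and put $S^{(j)}=S\cup\mathcal A_1\cup\cdots\cup\mathcal A_j$. We first prove that
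\begin{equation}\label{eq:key}
\Delta(S)\le\sum_{j=1}^3\rho_j\big(\Delta(S^{(j)})-\Delta(S^{(j-1)})\big)+o(s).
\end{equation}

Fix an active interval $T=[u,u')$ and cut it at the multiples of $s$. Each piece has $\Phi\ge-o(s)$, because the rest of its block has $\Phi\le o(s)$ by Proposition \ref{prop:slices}(i). So by Proposition \ref{prop:slices}(ii), the numbers
$$\eps_{j,k}=\E\,\big\|\operatorname{law}(d_{j,k}(x)\mid x^{(u')})-\pi_{j,k}\big\|_1$$
have sum $o(s)$ over $T$. It follows that
\begin{equation}\label{eq:maxent}
H(x^{(u)}\mid x^{(u')})\ge u'-u-\sum_T\bar h_{j,k}-o(s).
\end{equation}

Take $z$ from Lemma \ref{lem:active}(iii). Put $Y=Y_{u'}$ and $X=(x_T-z_T,\,x_{S\cap T})$, so that $X\prec(Y_u,Y)$. Order $T$ by base, and within each base from the lowest place upward. At a given place let $d$ and $e$ be the digits of $x$ and $z$. Let $\mathcal F$ consist of $Y$ and the earlier digits of $z_T$. Let $\mathcal G$ consist of $Y$, $X$ and the earlier digits of $x_T$. Expanding $H(x_T,z_T\mid Y)$ in two ways gives
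$$H(X\mid Y)+\sum_TH(d\mid\mathcal G)=\sum_TH(e\mid\mathcal F)+H(x_T\mid z_T,Y).$$
As $z$ and $Y$ are functions of $x^{(u')}$, the last term is at least $H(x^{(u)}\mid x^{(u')})-O(1)$. By \eqref{eq:maxent},
\begin{equation}\label{eq:window}
u'-u-H(Y_u\mid Y)\le\sum_T\big(\bar h_{j,k}+H(d\mid\mathcal G)-H(e\mid\mathcal F)\big)+o(s).
\end{equation}

At a place of $S$ the summand is at most $\bar h_{j,k}$, because $\mathcal G$ determines $d$. At any other place write the summand as $\beta-\beta'$, where
$$\beta=\log q_j-H(e\mid\mathcal F),\qquad\beta'=H(\pi_{j,k})-H(d\mid\mathcal G).$$
Now $\mathcal G$ determines $\mathcal F$ and the incoming borrow in $x_T-z_T$, and hence $d-e$ modulo $q_j$. Therefore
$$H(d\mid\mathcal G)\le H(d,e\mid\mathcal F)-H(d-e\mid\mathcal F).$$
Up to total variation $\eps_{j,k}$, the digit $d$ has law $\pi_{j,k}$ and is independent of $(e,\mathcal F)$. By the definition of $\eta_j$, the right side is thus at most $H(\pi_{j,k})-(1-\eta_j)\beta$, up to an error tending to $0$ with $\eps_{j,k}$. So $\beta-\beta'\le\rho_j\beta'$, up to errors with sum $o(s)$.

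Since $(Y,X)\prec x_S$, we have
$$\sum_{T_j}H(d\mid\mathcal G)\ge H(x_{T_j}\mid x_{S^{(j-1)}})-O(1).$$
Hence the sum of $\beta'$ over $\mathcal A_j\setminus S$ is at most $\Delta(S^{(j)})-\Delta(S^{(j-1)})+O(1)$. Now sum \eqref{eq:window} over the active intervals. By Lemma \ref{lem:active}, the left sides add up to at least
$$|S|-H(x_S)-O(1)=\Delta(S)+\sum_S\bar h_{j,k}-O(1).$$
This proves \eqref{eq:key}.

Rearranging \eqref{eq:key}, we get
\begin{equation}\label{eq:step}
\Delta(S)\le\sum_jp_j\Delta(S^{(j)})+o(s),\qquad p_j=\frac{\rho_j-\rho_{j+1}}{1+\rho_1}\ge0.
\end{equation}
We compare $\Delta$ with $g(S)=\sum_j(1-\eta_j)|S_j|$. By Lemma \ref{lem:active}(i) we have $|\mathcal A_j\setminus S|=|S|-|S_j|+O(1)$. Thus, up to $O(1)$,
\begin{align*}
\sum_j\rho_j\big(g(S^{(j)})-g(S^{(j-1)})\big)&=\sum_j\eta_j(|S|-|S_j|)\\
&=g(S)-(1-\eta)|S|\le\eta g(S).
\end{align*}
Equivalently,
$$\sum_jp_jg(S^{(j)})\le\lambda g(S)+O(1),\qquad\lambda=\frac{\rho_1+\eta}{\rho_1+1}<1.$$
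Each $S^{(j)}$ lies in $[v-4s,b_{i+1})$ and again consists of $O(1)$ runs of total size $O(s)$. We may therefore apply \eqref{eq:step} $m$ times, starting from $S(v)$, and finish with the trivial bound $\Delta(S)\le|S|\le g(S)/(1-\eta)$. This gives
$$|S(v)|-H(x_{S(v)})=\Delta(S(v))\le\frac{21\lambda^m}{1-\eta}s+o(s).$$
It remains to take $m$ large.
\end{proof}

Next we show that $r(v)$ is rarely far above $v$.

\begin{lem}\label{lem:range}
Fix $m$, and let $s,u\le L$. The number of multiples $v\in[8s,u]$ of $s$ with $r(v)>u$ is $O((\log L)^{2m})$.
\end{lem}
\begin{proof}
Let $1\le\sigma\le d\le2L$. We claim that in any subinterval of $[3,L]$ of length at most $d$, the integers $a$ with $\tau(a,a+\sigma)\ge a+d/2$ are covered by $O(\log L)$ intervals of length $\sigma$. Put $D=\lfloor d/(C\log L)\rfloor$ with $C$ large. The claim is trivial if $D<\sigma$. Otherwise it suffices to show that two such integers $a\le a'\le a+D$ satisfy $a'-a\ll\sigma$.

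Take triples $\xi,\xi'$ as in the definitions of $\tau(a,a+\sigma)$ and $\tau(a',a'+\sigma)$, with sums $O(2^{-a-d/2})$. Put $Q_j=q_j^{k_j(a+2D)}$ and $t_j=2^{a+2D}/Q_j\asymp1$. The integer vectors $(Q_j\xi_j)$ and $(Q_j\xi'_j)$ have size $O(2^{2D})$, and their inner products with $t$ are $O(2^{2D-d/2})$. So their vector product $z$ satisfies
$$|z|\ll2^{4D},\qquad|t\times z|\ll2^{4D-d/2}.$$
If $z\ne0$, then all $z_j$ are nonzero and $z_1Q_1/(z_2Q_2)=1+O(2^{4D-d/2})$. By (B) this forces $z_1Q_1=z_2Q_2$. Then $Q_2\mid z_1$, so $a\ll D$ and $\tau(a,a+\sigma)\ll D$, a contradiction.

Hence $\xi$ and $\xi'$ are proportional. As their sums are so small, they have at least two nonzero coordinates, say the first two. Let $n_j,n_j'\ll2^\sigma$ be their numerators. The equation $\xi_1\xi_2'=\xi_1'\xi_2$ shows that $q_1^{k_1(a'+\sigma)-k_1(a+\sigma)}$ divides $n_1'n_2$. Thus $a'-a\ll\sigma$, as claimed.

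Now suppose that $r(v)>u$, and put $a=v-4s$. Let $i$ be the first index with $b_i\ge u$. Only $O(1)$ values of $v$ have $i=0$. Otherwise round $b_0-a,\ldots,b_{i-1}-a,u-a$ up to powers of two $d_0,\ldots,d_i$. There are $O((\log L)^m)$ possible sequences, and $\tau(a,a+d_l)\ge a+d_{l+1}/2$ for each $l<i$. Apply the claim for $l=i-1,\ldots,0$. This confines $a$ to $O((\log L)^m)$ intervals of length $d_0<14s$.
\end{proof}

Given $\alpha>0$, call a multiple $v\ge8s$ of $s$ \emph{resonant} if there are $\xi_j\in q_j^{-k_j(v+3s)}\Z$ such that
\begin{gather*}
2^{-v-3s/2}\le\max_j|\xi_j|\le2^{-v+7s},\qquad|\xi_1+\xi_2+\xi_3|\le2^{-v-5s/2},\\
\sum_{(j,k)\in[v-7s,v+3s)}\|q_j^k\xi_j\|^2\le\alpha s.
\end{gather*}

\begin{lem}\label{lem:resonant}
For each $\eps>0$ there are $A,\alpha>0$ such that, if $A\log L\le s\le2A\log L$, then $O(L^{\eps})$ levels $v\le L$ are resonant.
\end{lem}
\begin{proof}
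Write $\xi_j=m_jq_j^{-k_j}$ with $k_j=k_j(v+3s)$. First fix the vector $(m_j)$, and suppose that it occurs for $R$ levels. For each of them the numbers $y_j=k_3\ln q_3-k_j\ln q_j$ are bounded by a constant $C_0$, and
$$\Big|\sum_jm_je^{y_j}\Big|\ll L^{-A}\max_j|m_j|.$$
Any three of these levels therefore give a point $(k^{(i)}_j)\in\Z^9$ of height $O(L)$ with $\det(\exp y_j^{(i)})=O(L^{-A})$.

Let $X\subset\R^9$ be the set where all $|y^{(i)}_j|\le C_0$ and this determinant vanishes. It is closed and definable in $\R_{\mathrm{an}}$. By the {\L}ojasiewicz inequality in the variables $y^{(i)}_j$, our $R^3$ points lie within $O(L^{-c_0A})$ of $X$, where $c_0>0$ depends only on the bases. By (C), they lie within $O(L^{-A'})$ of $O(L^{\eps/2})$ cells in $X$, where $A'\to\infty$ with $A$.

The determinant is a signed sum of six exponentials of linear forms. On a cell these forms are algebraic functions. Exponentials of algebraic functions with pairwise nonconstant differences are linearly independent (see \cite{Ax71}). So on each cell two of the six forms differ by a constant.

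For some $i$, the $i$-th level enters this difference through a term $k_j^{(i)}\ln q_j-k^{(i)}_{j'}\ln q_{j'}$ with $j\ne j'$. Given the cell and the other two levels, this term is known up to $O(L^{-A'})$. For large $A$ it then determines $k^{(i)}_j$, by (B). Hence $R^3\ll L^{\eps/2}R^2$, that is, $R\ll L^{\eps/2}$.

It remains to count the vectors $(m_j)$. Let $r_k$ be the nearest integer to $q_j^k\xi_j$, for $k_j(v-7s)\le k\le k_j$. The first of these is bounded and the last is $m_j$. The differences $r_{k+1}-q_jr_k$ are bounded, and they vanish unless $\|q_j^k\xi_j\|\ge1/(2q_j)$. So only $O(\alpha s)$ of these $O(s)$ differences are nonzero. For $\alpha$ small in terms of $A$ and $\eps$, this leaves $O(L^{\eps/2})$ vectors in all.
\end{proof}

An \emph{atom} of level $u$ is a maximal interval of integers on which all digits of level at least $u$ are constant. It has length $O(2^u)$, and the atom containing $x$ is $\approx x^{(u)}$.

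Let $u-a\ll s$, and let $J$ be an interval of length $2^{u-t}\ll2^u$. Bound the factors of $W_{a,u}$ above level $u-t$ by their maxima, and apply \eqref{eq:thick} and Proposition \ref{prop:slices}(i) to the others, one block at a time. This gives
\begin{equation}\label{eq:mass}
\sum_{x\in J}\max_{|h|\le2^a}W_{a,u}(x+h)\le2^{u-ct+o(s)}.
\end{equation}

\begin{prop}\label{prop:variance}
For each $\alpha>0$ there is $\kappa\in(0,c)$ such that the following holds for large $s$ and any scheme. Let $u=v+3s$ and $F=W_{v,u}-W_{v+s,u}$. Call an atom $J$ of level $u$ \emph{irregular} if $|\sum_{x\in J}F(x)|>2^{u-\kappa s}$. If $v\ge8s$ is not resonant, then $x_{S(v)}$ takes at most $2^{|S(v)|-\kappa s}$ values on the union of the irregular atoms.
\end{prop}
\begin{proof}
We expand in Fourier series modulo $\prod q_j^{k_j(u)}$. Each frequency is $\xi=\xi_1+\xi_2+\xi_3$, with unique $\xi_j\in q_j^{-k_j(u)}\Z$ satisfying $|\xi_j|<1/2$. Put $K(\xi)=\min(1,2^{-u}/\|\xi\|)$. We first show that
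\begin{equation}\label{eq:L2}
\sum_\xi|\widehat F(\xi)|^2K(\xi)^2\le2^{-\kappa_1s}
\end{equation}
for some $\kappa_1=\kappa_1(\alpha)\in(0,1)$.

Let $G$ be $W_{v,u}$ or $W_{v+s,u}$, and regard its omitted lower places as uniform. Then $|\widehat G(\xi)|$ is the product of $|\widehat\pi_{j,k}(q_j^k\xi_j)|$ over $[0,u)$. Each support contains two consecutive integers, so $|\widehat\pi_{j,k}(t)|\le2^{-c_1\|t\|^2}$ with $c_1>0$.

Fix an integer $l>3/c$. For $0\le i<l$, obtain $G_i$ from $G$ by replacing $\pi_{j,k}$ with a point mass at all places of $[v-7s,u)$ with $k\equiv i\pmod l$. On each block, up to bounded factors, this gives digit measures in the bases $q_j^l$ that satisfy \eqref{eq:c} with another positive constant. As in \eqref{eq:mass}, the average of $G_i$ over any interval of length $2^{u-t}$ is at most $2^{t+o(s)}$. Since $G_i$ has mean $1$, Parseval's identity for these moving averages gives
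$$\sum_{\|\xi\|\le2^{t-u-1}}|\widehat G_i(\xi)|^2\le2^{t+o(s)},\qquad\text{so}\qquad\sum_\xi|\widehat G_i(\xi)|^2K(\xi)^{3/2}\le2^{o(s)}.$$
Note that $|\widehat G|\le|\widehat G_i|$. As $v$ is not resonant, each $\xi$ falls under one of four cases.
\begin{enumerate}[(a)]
\item $\|\xi\|>2^{-u+s/2}$. Then $K^2\le2^{-s/4}K^{3/2}$.
\item $\max|\xi_j|<2^{-v-3s/2}$. The places below $v+s$ then contribute a factor $1+O(2^{-s/2})$ to both transforms. Hence $|\widehat F|\ll2^{-s/2}|\widehat W_{v+s,u}|$.
\item $\sum_{[v-7s,u)}\|q_j^k\xi_j\|^2>\alpha s$. Then $|\widehat G|\le2^{-c_1\alpha s/l}|\widehat G_i|$ for some $i$.
\item $|\xi_j|>2^{-v+7s}$ for some $j$. A shift by $h<2^{v-7s}$ changes the base-$q_j$ factor of $G$ on a set of density $O(2^{-7s})$, and $G\ll2^{3s}$. Averaging Parseval's identity over these shifts bounds the sum of $|\widehat G|^2$ over such $\xi$ by $O(2^{-s})$.
\end{enumerate}
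This proves \eqref{eq:L2}. Consequently, for every interval $J_0$ of length $O(2^u)$, the mean square over $x$ of $\sum_{h\in J_0}F(x+h)$ is $O(2^{2u-\kappa_1s})$.

Put $\gamma=\kappa_1/6$ and $\kappa=c\gamma/2$. Suppose that $x$ lies in an irregular atom $x+J_0$ and that $x'_{S(v)}=x_{S(v)}$. Round the endpoints of $J_0$ to multiples of $2^{u-\lceil\gamma s\rceil}$. By \eqref{eq:mass}, this changes the sum of $F$ by at most $2^{u-2\kappa s+o(s)}$. Replacing $x$ by $x'$ changes a proportion $O(2^{-4s})$ of the terms, and hence changes the sum by $O(2^{u-s})$. So
$$\Big|\sum_{h\in J_0}F(x'+h)\Big|\ge2^{u-\kappa s-1}$$
for one of $O(2^{2\gamma s})$ fixed intervals $J_0$. By Chebyshev's inequality, such $x'$ have density $O(2^{(2\gamma+2\kappa-\kappa_1)s})$, which is at most $2^{-\kappa s}$. Each value of $x_{S(v)}$ has density $2^{-|S(v)|}$, and the result follows.
\end{proof}

We can now construct the required integers. The pruning of the tree of atoms is in the spirit of the generalised Cantor sets of Badziahin and Velani \cite{BV11}.

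\begin{proof}[Proof of Theorem \ref{thm:general}]
Take $A,\alpha$ from Lemma \ref{lem:resonant} for $\eps/2$. Then take $\kappa$ from Proposition \ref{prop:variance}, and $m,\delta$ from Proposition \ref{prop:contraction}. Let $s=\lceil A\log\log N\rceil$, and let $L$ be the largest multiple of $2s$ with $q_1^{k_1(L)}\le N$.

Call a multiple $v\in[0,L)$ of $s$ \emph{exceptional} if $v<8s$, or $v$ is resonant, or $r(v)>L$. By Lemmas \ref{lem:range} and \ref{lem:resonant} there are $O(L^{\eps/2})$ such $v$. We use the scheme that is uniform in bases $q_2,q_3$ on $[v,v+3s)$ for each exceptional $v$, and equals $\mu_j$ everywhere else. It suffices to find $N^{c-\eps}$ integers $n\in[0,q_1^{k_1(L)})$ with $W_{0,L}(n)>0$. Then $E$ consists of the uniform positions and $O(1)$ leading positions.

If $v$ is exceptional, no atom of level $u=v+3s$ is irregular. Indeed, $F$ then involves only the first base, and it sums to zero over each interval $q_1^{k_1(v+s)}[t,t+1)$. By \eqref{eq:mass}, its sum over any interval is at most $2^{u-2cs+o(s)}$ in absolute value.

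The atoms whose levels are multiples of $s$ form a tree under inclusion. For an atom $J$ of level $u$ put
$$\omega(J)=2^{-s}W_{u,u+s}(J),\qquad\lambda(J)=2^{-u}\#J,\qquad f(J)=2^{-u}\sum_{x\in J}W_{u-2s,u}(x).$$
Below, $J'$ runs over the children of $J$, and $J''$ over the children of $J'$. By \eqref{eq:mass} we have
$$f(J)\le2^{o(s)}\lambda(J)^c,\qquad\sum\omega(J')\le2^{o(s)}.$$

Let $v$ be nonexceptional. An atom of level $v+3s$ is \emph{$v$-dangerous} if it is irregular and $\lambda(J)\ge2^{-\delta s/2}$. An atom of higher level is $v$-dangerous if the sum of $\omega(J')$ over its $v$-dangerous children is at least $2^{-\delta s/2}$.

We claim that no atom of level at least $r(v)$ is $v$-dangerous. Otherwise start from such an atom and repeatedly choose a $v$-dangerous child with probability proportional to $\omega$. On reaching level $v+3s$, choose $x$ uniformly from the atom. Change the scheme to be uniform on $S(v)$. On every block between $v-4s$ and the starting level we then have $\Phi\ge-\delta s/2-O(1)$. Above $v+3s$ this follows from the equality case of \eqref{eq:gibbs}, and below it from the bound on $\lambda$. Proposition \ref{prop:contraction} gives $H(x_{S(v)})>|S(v)|-\kappa s$. But $x$ always lies in an irregular atom, which contradicts Proposition \ref{prop:variance}.

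Call an atom \emph{safe} if it is not $v$-dangerous for any $v$. By the claim, all atoms of level $L$ are safe. Let $J$ be a safe atom of level $u\ge3s$. By the claim and Lemma \ref{lem:range}, its children can be $v$-dangerous for only $2^{o(s)}$ values of $v$. So its unsafe children have total weight $\omega$ at most $2^{-\delta s/2+o(s)}$.

If $J$ is not irregular, then $\sum\omega(J')f(J')\ge f(J)-2^{-\kappa s}$. If it is irregular, then it is short, and $f(J)\le2^{-c\delta s/2+o(s)}$. In both cases, with $\beta=\min(\kappa,c\delta/2)/2$,
$$\sum_{J'\text{ safe}}\omega(J')f(J')\ge f(J)-2^{-\beta s}.$$
For $u\ge4s$ we apply this twice and get
\begin{equation}\label{eq:twosteps}
\sum_{J''\text{ safe}}\omega(J')\omega(J'')f(J'')\ge f(J)-2^{-\beta s+o(s)}.
\end{equation}

Let $\gamma=\min(\beta/2,\eps)$. Call $J$ \emph{rich} if it is safe and $f(J)\ge\max(\lambda(J)/2,2^{-\gamma s})$. Suppose that $J$ is rich. Since $\sum\omega(J')\omega(J'')\lambda(J'')=f(J)$, the terms of \eqref{eq:twosteps} with $f(J'')<\lambda(J'')/2$ contribute at most $f(J)/2$. Since $\lambda(J)\le2f(J)$, the bound \eqref{eq:mass} gives
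$$\sum\omega(J')\omega(J'')\le2^{o(s)}f(J)^c.$$
So the terms with $f(J'')<2^{-\gamma s}$ contribute at most $2^{-c\gamma s+o(s)}f(J)$. The rich $J''$ therefore contribute at least $f(J)/3$. Each term is at most $2^{-2cs+o(s)}$. Hence $J$ contains at least $2^{(2c-\gamma-o(1))s}$ rich atoms $J''$ with $\omega(J')\omega(J'')>0$.

The interval $[0,q_1^{k_1(L)})$ consists of $O(1)$ atoms of level $L$, with $\sum f(J)=\sum\lambda(J)\ge1$. So one of them is rich. Descending from it, we obtain $N^{c-\gamma/2-o(1)}$ rich atoms of level $2s$ on which $W_{2s,L}>0$. Each has $f>0$, so it contains an integer $n$ with $W_{0,L}(n)>0$.
\end{proof}

It remains to verify Example \ref{ex:357}. The constant for base $3$ is known (see \cite{GP20}), and we include the short argument.

\begin{lem}\label{lem:constants}
We have $\eta(\sigma_3)\le0.37$, $\eta(\sigma_5)\le9/28$ and $\eta(\sigma_7)\le4/13$.
\end{lem}
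\begin{proof}
\emph{Base $3$.} With $\phi(t)=t\ln t-t+1$, put $\psi(t)=0.37\phi(t)-\phi((3-t)/2)$. We need $\sum\psi(f_i)\ge0$ for nonnegative $f_0,f_1,f_2$ with sum $3$. The function $\psi$ is first convex and then concave. Spread apart any two variables in the concave range until one reaches its boundary, and then average two variables in the convex range. This reduces the problem to
$$\chi(u)=\psi(1+2u)+2\psi(1-u)\ge0\qquad(-1/2\le u\le1).$$
Here $\chi(0)=\chi'(0)=0$, and $\chi''(u)$ has the sign of $0.48-1.26u$. Since $\chi(1)=3(0.37\ln3-\ln\frac32)>0$, the inequality follows.

For the other two bases we use a dual form. Suppose that for every $h\ge0$ on $\Z/p\Z$ with mean $1$, the function $G(x)=\prod_ah_{x+a}^{\sigma_p(a)/\eta}$ has sum at most $p$. Taking $h=p(P*\sigma_p)$ and using \eqref{eq:gibbs}, we get
$$\log p-H(P*\sigma_p)=\eta\,\E_P\log G\le\eta(\log p-H(P)).$$
So $\eta(\sigma_p)\le\eta$.

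Define the cyclic sums
\begin{gather*}
R_d=\sum h_xh_{x+d},\qquad T=\sum h_xh_{x+1}h_{x+2},\qquad Q=\sum h_xh_{x+1}h_{x+2}h_{x+3},\\
C=\sum h_xh_{x+3}(h_{x+1}+h_{x+2}),
\end{gather*}
and let $e_i$ be the elementary symmetric polynomials. After a rotation we can write $h=t+y$ with $t=\min h$, $y\ge0$ and $y_0=0$. Put $\ell=\sum y_x=p(1-t)$. Below, a form written without an argument is evaluated at $y$.

\emph{Base $5$.} Here $G(x)=(h_xh_{x+1}h_{x+2})^{28/27}$. By the AM--GM inequality,
$$(h_xh_{x+1}h_{x+2})^{1/27}\le(29-h_{x+3}-h_{x+4})/27.$$
So it suffices to show that $29T(h)-2Q(h)\le135$. Homogenizing and expanding gives
\begin{align*}
125(135-29T(h)+2Q(h))={}&125t^2(15\ell^2-52R_1-23R_2)\\
&+t\big(540\ell^3+500e_3-3625T-725\ell(2R_1+R_2)\big)\\
&+(27\ell^4-725\ell T+250Q).
\end{align*}
The first bracket is a circulant quadratic form. Its eigenvalues are $0$ and $-52\cos(2\pi k/5)-23\cos(4\pi k/5)>0$ for $k=1,2$.

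Next, $T=y_2y_3(y_1+y_4)\le\ell^3/27$ and $e_3\ge T$. Also $2R_1+R_2\le7\ell^2/12$, because $7\ell^2-12(2R_1+R_2)$ equals
$$(2y_1-y_2-y_3+2y_4)^2+3(y_1-y_2+y_3-y_4)^2+3(y_2-y_3)^2.$$
Since $540>3125/27+725\cdot7/12$ and $27>725/27$, the other two brackets are nonnegative.

\emph{Base $7$.} Here $G(x)=h_xh_{x+3}(h_{x+1}h_{x+2})^{5/8}$. Since $(ab)^{5/8}\le(2ab+3a+3b)/8$, it suffices to show that $2Q(h)+3C(h)\le56$. We have
\begin{align*}
343(56-2Q(h)-3C(h))={}&98t^2(15\ell^2-42R_1-35R_2-28R_3)\\
&+7t\big(32\ell^3-196(T+C)-49C-42\ell e_2\big)\\
&+(8\ell^4-686Q-147\ell C).
\end{align*}
The first bracket has eigenvalues $0$ and $14-14\cos(2\pi k/7)-7\cos(4\pi k/7)>0$ for $k=1,2,3$. In the other two we may scale $y$ so that $\ell=1$, and then $e_2\le5/12$. They are nonnegative provided that
\begin{equation}\label{eq:three}
T+C\le\frac1{16},\qquad C\le\frac1{24},\qquad\frac{14}3Q+C\le0.0544.
\end{equation}

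Put $u=y_1+y_5$, $v=y_2+y_6$, $m=y_3+y_4$ and $n=u+v=1-m$. Then
\begin{align*}
Q&=y_3y_4(uv-y_1y_6),\\
C&=y_4u(v-y_6)+y_3v(u-y_1)+y_3y_4(y_1+y_6)+y_1y_6(n-y_1-y_6),\\
T+C&=ny_3y_4+muv+y_1y_6(n-m-y_1-y_6).
\end{align*}
With $r=|n-m|$, the last line gives $T+C\le(1-r^2)/16+r^3/27\le1/16$.

Now let $\Psi=\beta Q+C$ with $\beta\in\{0,14/3\}$. For fixed $y_3,y_4,u,v$, the function $\Psi-y_1y_6(n-y_1-y_6)$ is affine in each of $y_1\in[0,u]$ and $y_6\in[0,v]$. At the corner $(u,v)$ its value is $ny_3y_4\le m^2n/4$. At the other three corners its value has the form $\beta a_1a_2a_3a_4+a_1a_2(a_3+a_4)$, where $(a_i)$ is a permutation of $(y_3,y_4,u,v)$.

Let $M\ge1/27$ bound these three values. Interpolating, and using $uv\le n^2/4$, we get
\begin{equation}\label{eq:fold}
\Psi\le M+y_1y_6(\gamma-y_1-y_6)\le M+\frac{\max(\gamma,0)^3}{27},\qquad\gamma=n+\frac{m^2}n-\frac{4M}{n^2}.
\end{equation}
For fixed $M\ge1/27$ the function $\gamma$ decreases with $m$, since $d\gamma/dn=2-n^{-2}+8Mn^{-3}>0$.

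For $\beta=0$ we can take $M=1/27$. The form $C$ is invariant under the map $x\mapsto2x$ on indices, which permutes the pairs $\{3,4\}$, $\{1,6\}$, $\{2,5\}$ cyclically. So in bounding $C$ we may assume that $m\ge1/3$. Then $\gamma\le1/2$ and $C\le1/24$.

Let $\beta=14/3$. If $m\le0.29$, then $\Psi\le\frac1{24}+\frac7{24}(mn)^2<0.0541$. In general the three corner values are at most $\frac1{27}+\frac7{24}(mn)^2$. They are also at most
$$\max_{0\le z\le1}\frac{z^2(1-z)(13-7z)}{24}<0.0529,$$
where the maximum is attained at $z=(15-\sqrt{43})/14$. We may therefore use \eqref{eq:fold} with the following values, evaluating $\gamma$ at the left endpoint of each range.
$$
\begin{array}{c|c|c|c}
m&M&\text{bound for }\gamma&\text{bound for }\Psi\\ \hline
{[0.29,0.33]}&0.0513&0.43&0.0543\\
{[0.33,0.35]}&0.0522&0.37&0.0541\\
{[0.35,1]}&0.0529&0.34&0.0544
\end{array}
$$
This proves \eqref{eq:three}.
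\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graham}]
For $q=3,5,7$, condition $\sigma_q^{(l)}$ to avoid the base-$q^l$ digit $(q^l-1)/2$. For large $l$, Lemmas \ref{lem:stable} and \ref{lem:constants} show that these measures satisfy the hypotheses of Theorem \ref{thm:general} in the bases $3^l,5^l,7^l$, with $\theta>0.012$. Apply that theorem with $q_1=p^l$ and a sufficiently small exponent in place of $\eps$.

By Kummer's theorem, $\nu_q\binom{2n}{n}$ is the number of carries when $n$ is added to itself in base $q$. A permitted base-$q^l$ digit consists of base-$q$ digits at most $(q-1)/2$, so it starts no carry. At least one of them is smaller than $(q-1)/2$, so it also stops any incoming carry. Hence $p\nmid\binom{2n}{n}$, and each of the other two valuations is at most $2l\cdot\#E$. Discarding the integers $n<N^{1/100}$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

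\bibitem{AG76} R. Ahlswede and P. G\'acs, \emph{Spreading of sets in product spaces and hypercontraction of the Markov operator}, Ann. Probab. \textbf{4} (1976), 925--939.

\bibitem{Ax71} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem{BV11} D. Badziahin and S. Velani, \emph{Multiplicatively badly approximable numbers and generalised Cantor sets}, Adv. Math. \textbf{228} (2011), 2766--2796.

\bibitem{BW93} A. Baker and G. W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. \textbf{442} (1993), 19--62.

\bibitem{BC25} T. F. Bloom and E. Croot, \emph{Integers with small digits in multiple bases}, arXiv:2509.02835.

\bibitem{CS24} E. Corso and P. Shmerkin, \emph{Dynamical self-similarity, $L^q$-dimensions and Furstenberg slicing in $\R^d$}, arXiv:2409.04608.

\bibitem{CMS24} E. Croot, H. Mousavi and M. Schmidt, \emph{On a conjecture of Graham on the $p$-divisibility of central binomial coefficients}, Mathematika \textbf{70} (2024); arXiv:2201.11274.

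\bibitem{DJS24} J.-M. Deshouillers, P. Jelinek and L. Spiegelhofer, \emph{Binary-ternary collisions and the last significant digit of $n!$ in base 12}, arXiv:2412.09124.

\bibitem{DR11} J.-M. Deshouillers and I. Z. Ruzsa, \emph{The least nonzero digit of $n!$ in base 12}, Publ. Math. Debrecen \textbf{79} (2011), 395--400.

\bibitem{DS25} M. Drmota and L. Spiegelhofer, \emph{The joint distribution of binary and ternary digit sums}, arXiv:2501.00850.

\bibitem{EGRS75} P. Erd\H{o}s, R. L. Graham, I. Z. Ruzsa and E. G. Straus, \emph{On the prime factors of $\binom{2n}{n}$}, Math. Comp. \textbf{29} (1975), 83--92.

\bibitem{GP20} Y. Gu and Y. Polyanskiy, \emph{Non-linear log-Sobolev inequalities for the Potts semigroup and applications to reconstruction problems}, arXiv:2005.05444.

\bibitem{Ha18} P. Habegger, \emph{Diophantine approximations on definable sets}, Selecta Math. \textbf{24} (2018), 1633--1675; arXiv:1608.04547.

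\bibitem{Ho14} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{Je26} P. Jelinek, \emph{Ratio of sum of digits functions in two bases}, arXiv:2608.14241.

\bibitem{MS26} C. M\"ullner and A. Shubin, \emph{Local theorem for primes in several bases}, arXiv:2612.39654.

\bibitem{Po15} C. Pomerance, \emph{Divisors of the middle binomial coefficient}, Amer. Math. Monthly \textbf{122} (2015), 636--644.

\bibitem{Sh19} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem{So18} B. Sobolewski, \emph{On the last nonzero digits of $n!$ in a given base}, arXiv preprint, 2018.

\bibitem{Sp23} L. Spiegelhofer, \emph{Collisions of digit sums in bases 2 and 3}, Israel J. Math. \textbf{258} (2023), 475--502.

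\bibitem{Ta10} T. Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\bibitem{Wu19} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. \textbf{189} (2019), 707--751.

\end{thebibliography}
\end{document}
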